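\documentclass[12pt]{amsart}

\title{Eigenvalue multiplicities of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{abstract}
We prove that the first positive eigenvalue of the Laplacian on a closed surface of genus $g$ has multiplicity $O(g/\log g)$, uniformly over all Riemannian metrics, improving the linear bounds of Besson, Nadirashvili and S\'evennec. We also show that the second eigenvalue of a connected graph of bounded degree on $n$ vertices has multiplicity $O(n/\log n)$. The proofs use a trace formula with non-negative terms, after a change of weight adapted to the eigenvalue.
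\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian surface, and let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of its Laplacian. The \emph{multiplicity} $m_k(M)$ is the dimension of the eigenspace of $\lambda_k$. In contrast with what happens in higher dimensions, this number is bounded in terms of $k$ and the topology of $M$. The problem is to determine how fast it can grow with the genus.

\subsection*{Topological bounds}
The first bound, quadratic in the genus $g$, is due to Cheng \cite{Cheng}. Besson \cite{Besson} lowered it to $m_k\leq 4g+2k+1$ for orientable surfaces, with a similar linear bound for non-orientable ones, and Nadirashvili \cite{Nad} refined these inequalities. S\'evennec \cite{Sev} proved that $m_1(M)\leq 5-\chi(M)$ when the Euler characteristic $\chi(M)$ is negative, which reads $m_1\leq 2g+3$ in the orientable case. All these results come from the topology of nodal sets.

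The largest known multiplicities have order $\sqrt g$ \cite{CdV,CC}. Colin de Verdi\`ere \cite{CdV} conjectured an exact formula of that order for the maximum. The formula is false in genus $10$ and $17$ \cite{FGPP}, but these examples say nothing about the growth rate. To our knowledge, it was not known whether the maximum is $o(g)$, even among hyperbolic metrics.

\subsection*{Negatively curved surfaces}
Sublinear bounds have been obtained under geometric hypotheses. Fortier Bourque and Petri \cite{FPlinear} proved such bounds for hyperbolic surfaces whose first eigenvalue is not too small. Letrouit and Machado \cite{LM} showed that $m_1=O(g/\log\log g)$ when the curvature is pinched between two negative constants and the injectivity radius is bounded below. For hyperbolic surfaces, He, Wu and Zhang \cite{HWZ} showed that $m_1=o(g)$ as long as there are $o(g)$ short closed geodesics.

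\subsection*{Arbitrary metrics}
We show that no hypothesis on the metric is needed.

\begin{thm}\label{thm:main}
For every $k\geq1$, there exists a constant $A_k>0$ such that
\[
m_k(M)\leq A_k\,\frac{|\chi(M)|}{\log(1+|\chi(M)|)}
\]
for every closed connected smooth Riemannian surface $M$ with $\chi(M)<0$.
\end{thm}

In terms of the genus, the case $k=1$ takes the following form.

\begin{cor}
There exists a constant $A>0$ such that $m_1(M)\leq A\,g/\log g$ for every Riemannian metric on a closed orientable surface $M$ of genus $g\geq2$.
\end{cor}

This settles the question of sublinearity, and improves the bound of \cite{LM} in its own setting. It does not reach the conjectured order $\sqrt g$.

\subsection*{Comments on the proof}
Our use of positivity resembles the way Fortier Bourque and Petri \cite{FPkiss} bound the multiplicity of the shortest length in a hyperbolic manifold. They arrange for the terms of a trace formula to have known signs, so that all but the ones to be counted can be discarded. As in \cite{FPlinear}, we exchange the roles of the two sides and count eigenvalues.

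For a general metric, this cannot be done with the Laplacian itself, since arbitrarily many eigenvalues can lie arbitrarily close to $\lambda_1$ \cite{CdV}. However, $m_k(M)$ is the nullity of the quadratic form $\int(|\nabla f|^2-\lambda_kf^2)$, and we are free to diagonalize this form with respect to any measure. We cover $M$, apart from some annuli, by $O(g)$ discs. Each disc is given a mass equal to its \emph{capacity} for this form, relative to a neighborhood of combinatorial radius about $\log g$. With this choice, the paths that return to a disc at time $t$ without leaving its neighborhood contribute at most $1/t$ to the trace formula. The capacities can be arbitrarily small, and the main point is that the resulting operator is nevertheless bounded below uniformly (Proposition~\ref{prop:lower}). This lets us take $t$ of order $\log g$.

The remaining paths are suppressed by deleting a few discs at random. Deleting a sparse set before taking a trace is an idea of Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ}, who also use the fact that few balls can carry an eigenvalue beyond the one being studied. It was brought to surfaces in \cite{LM}. The random version, which exploits the number of vertices visited by a walk, comes from McKenzie, Rasmussen and Srivastava \cite{MRS}.

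\subsection*{Graphs}
The same method applies to graphs. A \emph{Schr\"odinger operator} on a graph is a real symmetric matrix $H$, indexed by the vertices, whose off-diagonal entries are negative on edges and zero elsewhere. The Laplacian and minus the adjacency matrix are examples.

\begin{thm}\label{thm:graphs}
There exists a constant $B>0$ such that for every connected graph with $n$ vertices and maximal degree $d\geq2$, the second smallest eigenvalue of any Schr\"odinger operator on it has multiplicity at most $Bdn/\log n$.
\end{thm}

For adjacency matrices and fixed $d$, the bound $O(n/\log\log n)$ was the key step in the solution of the equiangular lines problem with a fixed angle \cite{JTYZZ}. It was improved to $n/(\log n)^{1/5-o(1)}$ for regular graphs in \cite{MRS}, while examples with multiplicity of order $\sqrt{n/\log n}$ are given in \cite{HSZZ}. The proof of Theorem~\ref{thm:graphs} in Section~\ref{sec:graphs} is short and can be read first.

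\section{Discs and tubes}\label{sec:cover}

Until the end of Section~\ref{sec:mult}, we fix $k\geq 1$ and $M$, and write $n:=|\chi(M)|$ and $\lambda:=\lambda_k$. The letters $c$ and $C$ denote positive constants that depend only on $k$ and may change from line to line. In view of the linear bounds quoted above, we may assume that $n$ is large. Let $dA$ be the area measure of $M$ and let
\[
Q(f):=\int_M\left(|\nabla f|^2-\lambda f^2\right)dA\qquad\text{for }f\in H^1(M).
\]
This form has index at most $k$ and nullity $m_k(M)$.

An open set is \emph{stable} if its first Dirichlet eigenvalue is larger than $\lambda$. Open subsets of stable sets are stable, and so are open sets of small enough area.

\begin{lem}\label{lem:unstable}
There are no $k+1$ unstable open sets with pairwise disjoint closures.
\end{lem}
\begin{proof}
Otherwise, some non-zero linear combination $f$ of their first Dirichlet eigenfunctions is orthogonal to the first $k$ eigenfunctions of $M$. Since $Q(f)\leq0$, the function $f$ is an eigenfunction of $M$. It vanishes outside the union of the closures, which is not all of $M$ by connectedness. This contradicts unique continuation.
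\end{proof}

From now on, distances, balls and the injectivity radius refer to the hyperbolic metric in the conformal class of $M$. A \emph{scale} is a $1$-Lipschitz function $\sigma$ on $M$ with $0<\sigma\leq\min\{1,\inj\}$. The \emph{$\sigma$-size} of a set is the least number of balls of the form $B(z,\sigma(z)/10)$ needed to cover it. Note that if a set is contained in a ball of radius $r\leq C$ and $\sigma\geq cr$ on that set, then it has bounded $\sigma$-size. A \emph{tube} is an open subset of $M$ identified with $S^1\times(\alpha,\beta)$, and its \emph{leaves} are the circles $S^1\times\{u\}$.

\begin{prop}\label{prop:tubes}
There are a scale $\sigma$ and at most $Cn$ disjoint tubes such that
\begin{itemize}
\item every ball $B(z,\sigma(z)/10)$ is stable, and so is every relatively compact open subset of a tube;
\item the boundary of each tube has $\sigma$-size at most $C$, and the complement of the union of the tubes has $\sigma$-size at most $Cn$.
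\end{itemize}
\end{prop}
\begin{proof}
We choose unstable balls $B(p_1,r_1),B(p_2,r_2),\ldots$ one at a time. Among the unstable balls whose closure is disjoint from the closures of those already chosen, we take one whose radius is at most twice the infimum. By Lemma~\ref{lem:unstable}, this stops after $k'\leq k$ steps. Define
\[
\sigma_0:=\min\{1,\inj\},\qquad \sigma_l:=\min\{\sigma_{l-1},\,r_l+\dist(\cdot,p_l)\},\qquad \sigma:=\sigma_{k'}.
\]
Suppose that $B(z,r)$ is unstable, where $r=\sigma(z)/10$, and let $l$ be the first index such that its closure meets that of $B(p_l,r_l)$. Then $r_l\leq2r$ and $\dist(z,p_l)\leq3r$. This gives $\sigma(z)\leq5r$, a contradiction.

Next, we construct by induction on $l$ at most $Cn$ disjoint tubes whose leaves and boundaries have bounded $\sigma_l$-size, and whose complement has $\sigma_l$-size at most $Cn$.

For $l=0$, we use the collar lemma \cite[Chapter 4]{Buser}, applied to the orientation cover if needed. The set $\{\inj<1/10\}$ is a disjoint union of at most $Cn$ tubular neighborhoods of simple closed geodesics. Removing these geodesics leaves tubes foliated by equidistant curves. The length of each leaf or boundary curve is at most $C$ times the injectivity radius at any of its points. The set $\{\inj\geq1/10\}$ has $\sigma_0$-size at most $Cn$ because the hyperbolic area of $M$ is $2\pi n$.

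To pass from $l-1$ to $l$, let $K$ be the closed ball of radius $r:=\sigma_{l-1}(p_l)/2$ around $p_l$, and remove from the tubes all the leaves that meet $K$. Since $K$ is compact and connected, each tube is replaced by at most two. Every removed point is joined to $p_l$ by a chain of boundedly many balls $B(z,\sigma_{l-1}(z)/10)$. The removed set therefore lies in $B(p_l,Cr)$ and satisfies $\sigma_{l-1}\geq cr$, so it has bounded $\sigma_{l-1}$-size. Outside the interior of $K$ we have $\sigma_l\geq\sigma_{l-1}/3$, so that sizes there increase by at most a bounded factor. In $K$, the function $\sigma_l$ is comparable to $\min\{r,r_l+\dist(\cdot,p_l)\}$. If $r_l<r$, we add the tube $\{r_l<\dist(\cdot,p_l)<r\}$, foliated by concentric circles. Its leaves have bounded $\sigma_l$-size, and in all cases so does the rest of $K$. This completes the induction.

It remains to cut each tube $S^1\times(\alpha,\beta)$ into stable pieces. Let $u_0:=\alpha$ and, as long as $u_l<\beta$, let $u_{l+1}>u_l$ be the supremum of the $u\leq\beta$ such that $S^1\times(u_l,u)$ is stable. The sets $S^1\times(u_l,u_{l+2})$ are unstable, and those with $l=1,4,7,\ldots$ have disjoint closures. By Lemma~\ref{lem:unstable}, the process reaches $\beta$ after boundedly many steps. Cutting along the leaves $S^1\times\{u_l\}$ gives the required tubes.
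\end{proof}

Choose a maximal family of disjoint balls $B(z_j,\rho_j/3)$, $j\in J$, where $\rho_j:=\sigma(z_j)/1000$. We write
\[
D_j(r):=B(z_j,r\rho_j)\qquad\text{and}\qquad D_j:=D_j(2).
\]
The discs $D_j(1)$ cover $M$ by maximality. Two indices $i$ and $j$, possibly equal, are \emph{neighbors} if $D_i(4)$ meets $D_j(4)$. In that case $\rho_i\leq1.01\rho_j$ and $D_i(4)\subset D_j(13)$. By comparing areas, each disc $D_j(21)$ meets boundedly many discs $D_i(21)$.

The index $j$ is \emph{deep} if the closure of $D_j(20)$ lies in a tube, and \emph{ordinary} otherwise. There is no bound on the number of deep indices, so we group them. Let $\calG$ be the graph obtained from the graph of neighbors on $J$ by identifying, for each tube, all its deep indices to a single vertex. The vertex containing $j$ is denoted by $[j]$. Let $I\subset J$ be the set of neighbors of ordinary indices, which includes the ordinary indices themselves.

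\begin{lem}\label{lem:graph}
The graph $\calG$ has degree at most $C$, and no two of its vertices coming from tubes are adjacent. The set $I$ has at most $Cn$ elements, at most $C$ of which belong to any one vertex. For each vertex $a$, the union $N(a)$ of the discs $D_i(4)$ over all neighbors $i$ of indices in $a$ is stable.
\end{lem}
\begin{proof}
If $j$ is ordinary, then $D_j(21)$ meets the complement of the tubes, so there are at most $Cn$ such indices. If $j$ is also a neighbor of a deep index of a tube $T$, then $z_j\in T$ and $D_j(21)$ meets $\partial T$, so there are at most $C$ possibilities for $j$ given $T$. Deep neighbors lie in the same tube. This proves the first two sentences. The set $N(a)$ is either contained in $B(z_j,\sigma(z_j)/10)$ for some $j$ or relatively compact in a tube, hence is stable.
\end{proof}

\section{Supersolutions}\label{sec:super}

A \emph{supersolution} on an open set is a smooth positive function $h$ with $-\Delta h\geq\lambda h$. Every stable set carries one, namely a first Dirichlet eigenfunction on each component. If $h$ is a supersolution, $f$ is smooth, $\theta\geq0$ is $C^1$, and $\theta f^2$ has compact support in the domain of $h$, then
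\begin{equation}\label{eq:jacobi}
\int\theta\left(|\nabla f|^2-\lambda f^2\right)dA\geq\int\theta h^2|\nabla(f/h)|^2\,dA-\int f^2\langle\nabla\theta,\nabla\log h\rangle\,dA.
\end{equation}
This is the usual ground state substitution. It follows by expanding $h^2|\nabla(f/h)|^2=|\nabla f-f\nabla\log h|^2$, integrating the cross term by parts, and using $\Delta\log h+|\nabla\log h|^2\leq-\lambda$.

Both integrals on the right of \eqref{eq:jacobi} are conformally invariant. Moreover, supersolutions are superharmonic, which is also a conformally invariant property. This is why the estimates below do not depend on the metric.

We equip $D_j(4)$ with the hyperbolic metric rescaled so that its radius is $4$, and denote the corresponding area measure by $dA_j$. These discs are uniformly bi-Lipschitz to a Euclidean disc. Norms and gradients on $D_j(4)$ and its subsets are taken in this metric. The first lemma is in the spirit of Moser \cite{Moser}.

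\begin{lem}\label{lem:moser}
Let $h$ be a positive superharmonic $C^1$ function on $D_j(4)$, scaled so that $\log h$ has mean zero on $D_j(3)$. Then $h\geq c$ on $D_j$, and
\[
\|\nabla\log h\|_{L^2(D_j(3))}\leq C\qquad\text{and}\qquad\|h\|_{L^{12}(D_j(3))}\leq C.
\]
\end{lem}
\begin{proof}
Testing $-\Delta h\geq0$ against $\zeta^2/h$ for a cutoff function $\zeta$ gives $\int\zeta^2|\nabla\log h|^2\leq4\int|\nabla\zeta|^2$, which proves the gradient bound. Thus $\log h$ is bounded in $H^1(D_j(3))$, and the bound in $L^{12}$ follows from Trudinger's inequality. Since $\log h$ is superharmonic, its value at a point of $D_j$ is at least its mean on the ball of radius $1$ around that point, which is at least $-C$.
\end{proof}

\begin{lem}\label{lem:poincare}
Let $h$ be a supersolution on $D_j(4)$, and let $E(f):=\int_{D_j}h^2|\nabla(f/h)|^2\,dA_j$ for $f\in H^1(D_j)$. Then
\begin{equation}\label{eq:poincare}
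\int_{D_j}f^2\,dA_j\leq C\,E(f)\qquad\text{whenever }\int_{D_j}\frac fh\,dA_j=0.
\end{equation}
Moreover, for every $\eps>0$ there are functions $\omega_p$ on $D_j$, whose number and sup norms are bounded in terms of $\eps$ only, such that every $f$ satisfies
\begin{equation}\label{eq:compact}
\|f\|_{L^6(D_j)}^2\leq\eps E(f)+\sum_p\left(\int_{D_j}f\omega_p\,dA_j\right)^2.
\end{equation}
\end{lem}
\begin{proof}
Scale $h$ as in Lemma~\ref{lem:moser}, which does not change $E$, and let $\varphi:=f/h$. Then $\|\nabla\varphi\|_2^2\leq CE(f)$ and $\|f\|_6\leq\|h\|_{12}\|\varphi\|_{12}\leq C\|\varphi\|_{12}$. The Sobolev--Poincar\'e inequality gives \eqref{eq:poincare}.

On a Euclidean disc, $H^1$ embeds compactly in $L^{12}$. For every $\eps'>0$, there are therefore finitely many bounded functions $\omega_p'$ such that $\|\varphi\|_{12}^2\leq\eps'\|\nabla\varphi\|_2^2+\sum_p(\int\varphi\omega_p')^2$ for all $\varphi$. We transfer this inequality to $D_j$ and take for $\omega_p$ a constant multiple of $\omega_p'/h$, which is bounded because $h\geq c$.
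\end{proof}

If $\Omega\supset D_j(4)$ is stable, we define the \emph{capacity} of $D_j$ in $\Omega$ by
\begin{equation}\label{eq:capacity}
v(D_j,\Omega):=\min\left\{Q(u)\,:\,u\in H_0^1(\Omega),\ \int_{D_j}u\,dA_j=1\right\}.
\end{equation}
The minimum is attained and positive by stability, and a bump function shows that it is at most $C$. The next lemma says that if the capacity is small, then all supersolutions are nearly proportional on $D_j$. It is essential for us that the bound is linear in the capacity.

\begin{lem}\label{lem:compare}
Let $h$ and $h'$ be supersolutions on a stable set $\Omega\supset D_j(4)$. Then
\[
\|\nabla\log(h/h')\|_{L^{3/2}(D_j)}\leq C\,v(D_j,\Omega).
\]
\end{lem}
\begin{proof}
Write $v:=v(D_j,\Omega)$ and $w:=\log(h/h')$. Let $\eta$ be a continuous probability density on $\RR$, and let $\theta:=\int_w^\infty\eta$. We add \eqref{eq:jacobi} for the pair $(\theta,h)$ to \eqref{eq:jacobi} for the pair $(1-\theta,h')$, and drop the non-negative terms. Since $\nabla\theta=-\eta(w)\nabla w$, this gives
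\begin{equation}\label{eq:eta}
Q(u)\geq\int_\Omega u^2\,\eta(w)\,|\nabla w|^2\,dA
\end{equation}
for $u\in C_c^\infty(\Omega)$, and then for $u\in H_0^1(\Omega)$ by Fatou's lemma.

Let $u$ be the minimizer in \eqref{eq:capacity}. It is non-negative because $Q(|u|)=Q(u)$. Its Euler--Lagrange equation says that $-\Delta u-\lambda u$ is a bounded non-negative function, so $u$ is $C^1$, superharmonic and positive on $D_j(4)$. By Lemma~\ref{lem:moser}, its infimum on $D_j$ is at least $c\int_{D_j}u\,dA_j=c$.

The rest is a truncation argument of the kind used by Boccardo and Gallou\"et \cite{BG}. For $b\in\RR$, let
\[
\eta(x):=\frac1{4v}\left(1+\frac{|x-b|}v\right)^{-3/2}\quad\text{and}\quad G:=\sgn(w-b)\left[\left(1+\frac{|w-b|}v\right)^{1/4}-1\right].
\]
Then $\eta(w)|\nabla w|^2=4v|\nabla G|^2$. Since $Q(u)=v$, inequality \eqref{eq:eta} yields $\|\nabla G\|_{L^2(D_j)}\leq C$. We choose $b$ so that $G$ has mean zero on $D_j$, which implies $\|G\|_{L^{18}(D_j)}\leq C$. The lemma now follows from H\"older's inequality and the identity $|\nabla w|=4v(1+|G|)^3|\nabla G|$.
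\end{proof}

\section{A weighted trace formula}\label{sec:weight}

\subsection{The weight}
For a vertex $a$ of $\calG$, let $U_r(a)$ be the union of the discs $D_j(4)$ such that $[j]$ is within distance $r$ of $a$ in $\calG$. Given an integer $s\geq1$, we call $i\in I$ \emph{regular} if $U_{s+1}(a)$ is stable for every vertex $a$ within distance $1$ of $[i]$, and \emph{exceptional} otherwise.

If $a$ and $a'$ are at distance more than $2s+4$, then $U_{s+1}(a)$ and $U_{s+1}(a')$ have disjoint closures. By Lemma~\ref{lem:unstable}, the vertices $a$ for which $U_{s+1}(a)$ is unstable lie in at most $k$ balls of radius $2s+4$. By Lemma~\ref{lem:graph}, there are at most $C^s$ exceptional indices. We fix
\[
s:=\lfloor c_0\log n\rfloor
\]
with $c_0>0$ small enough that there are at most $\sqrt n$ of them.

For each vertex $a$, we choose a supersolution $h_a$ on $U_{s+1}(a)$ if that set is stable, and on the smaller set $N(a)$ otherwise. We write $h_j:=h_{[j]}$ and
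\[
E_j(f):=\int_{D_j}h_j^2\,|\nabla(f/h_j)|^2\,dA_j,\qquad E(f):=\sum_{j\in J}E_j(f).
\]
If $i\in I$ is regular, let $\Omega_i:=U_s([i])$ and $v_i:=v(D_i,\Omega_i)$. If $i$ is exceptional, let $v_i:=1$. In both cases $0<v_i\leq C$. Finally, let
\[
\|f\|_0^2:=\sum_{i\in I}v_i\int_{D_i}f^2\,dA_i.
\]

\begin{prop}\label{prop:lower}
There is a constant $C_1$, depending only on $k$, such that
\[
E(f)\leq C_1\left(Q(f)+C_1\|f\|_0^2\right)\qquad\text{for every }f\in H^1(M).
\]
\end{prop}
\begin{proof}
We may assume that $f$ is smooth. Let $(\psi_j)_{j\in J}$ be a smooth partition of unity such that $\psi_j$ is supported in $D_j(3)$, is at least $c$ on $D_j$, and has gradient at most $C$ in the rescaled metric. Summing \eqref{eq:jacobi} over the pairs $(\psi_j,h_j)$ gives
\[
Q(f)\geq c\,E(f)-\int_Mf^2\,\Phi,\qquad\text{where}\quad\Phi:=\sum_{j\in J}\langle\nabla\psi_j,\nabla\log h_j\rangle\,dA.
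\]
Since $\sum_j\nabla\psi_j=0$, on the disc $D_i$ we can write
\[
\Phi=\sum_j\langle\nabla\psi_j,\nabla\log(h_j/h_i)\rangle\,dA_i,
\]
where the sum is over the neighbors $j$ of $i$.

If $i\notin I$, then all these neighbors are deep and lie in one tube. In that case $h_j=h_i$ and $\Phi$ vanishes on $D_i$. If $i\in I$, we claim that
\[
\|\nabla\log(h_j/h_i)\|_{L^{3/2}(D_i)}\leq Cv_i.
\]
For regular $i$ this is Lemma~\ref{lem:compare}, since $h_i$ and $h_j$ are both defined on $\Omega_i$. For exceptional $i$ it follows from Lemma~\ref{lem:moser}, since they are both defined on $D_i(4)$. By H\"older's inequality, \eqref{eq:compact} and the bound $v_i\leq C$, we get
\[
\int_Mf^2\,\Phi\leq C\sum_{i\in I}v_i\|f\|_{L^6(D_i)}^2\leq C\eps\,E(f)+C_\eps\|f\|_0^2
\]
for every $\eps>0$. Taking $\eps$ small enough proves the proposition.
\end{proof}

The measure defining $\|\cdot\|_0$ may vanish inside the tubes, so we add a negligible term to it. If $E(f)+\|f\|_0^2=0$, then $f$ is a multiple of $h_j$ on each $D_j$ and vanishes on one of them, so $f=0$ by connectedness. By Rellich's theorem, there is thus a number $\tau>0$, depending on $M$, such that
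\begin{equation}\label{eq:tau}
\tau\int_Mf^2\,dA\leq\frac1n\left(E(f)+\|f\|_0^2\right)\qquad\text{for every }f\in H^1(M).
\end{equation}
We also require that $\tau\,dA\leq dA_j$ on every $D_j$, and define
\[
dV:=\tau\,dA+\sum_{i\in I}v_i\mathbf 1_{D_i}\,dA_i.
\]
Then $dV\leq C\,dA_j$ on every $D_j$. From now on, $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and inner product of $L^2(M,dV)$.

Functions of low energy are detected by $O(n)$ linear forms.

\begin{lem}\label{lem:detect}
For each $i\in I$, there are at most $C$ functions $\omega_{i,p}$ on $D_i$, bounded by $C$, such that
\[
\|f\|^2\leq C\sum_{i\in I}\sum_pv_i\left(\int_{D_i}f\omega_{i,p}\,dA_i\right)^2\qquad\text{whenever }Q(f)\leq\|f\|^2.
\]
\end{lem}
\begin{proof}
Let $S$ be the double sum, formed with the functions from \eqref{eq:compact}. By \eqref{eq:tau} and \eqref{eq:compact},
\[
\|f\|^2\leq2\|f\|_0^2+E(f)/n\leq(C\eps+1/n)E(f)+CS.
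\]
Proposition~\ref{prop:lower} gives $E(f)\leq C_1(1+C_1)\|f\|^2$. The first term on the right is therefore at most $\|f\|^2/2$ if $\eps$ is a small enough constant and $n$ is large.
\end{proof}

\subsection{The formula}
For an open set $\Omega\subset M$, let $L_\Omega$ be the self-adjoint operator on $L^2(\Omega,dV)$ defined by the form $Q$ on $H_0^1(\Omega)$. We denote its eigenvalues by $\mu_1(\Omega)\leq\mu_2(\Omega)\leq\cdots$ and a corresponding orthonormal basis of eigenfunctions, extended by zero, by $(f_l^\Omega)$. By Proposition~\ref{prop:lower},
\begin{equation}\label{eq:bottom}
\mu_1(\Omega)\geq-C_1.
\end{equation}
The index and nullity of $Q$ do not depend on the measure. Hence $L_M$ has at most $k$ negative eigenvalues, and its kernel has dimension $m_k(M)$.

Fix $t\geq4$. We use the Feynman--Kac formula in the following form (see \cite[\S\S4.4, 6.1, 6.2]{FOT}). There is a finite positive measure $P$ on the continuous paths $\gamma:[0,t]\to M$ such that
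\begin{equation}\label{eq:FK}
\sum_le^{-t\mu_l(\Omega)}\,(f_l^\Omega,\xi)^2=\int_{\{\gamma\subset\Omega\}}\xi(\gamma(0))\,\xi(\gamma(t))\,dP(\gamma)
\end{equation}
for every open set $\Omega$ and every bounded measurable function $\xi$. To obtain $P$, take the diffusion associated with the Dirichlet integral on $L^2(M,dV)$, which is a time change of Brownian motion. Start it from the measure $dV$ and weight its paths by $\exp\left(\lambda\int_0^t\frac{dA}{dV}(\gamma(r))\,dr\right)$. The density $dA/dV$ is bounded above and below by positive numbers.

For $i\in I$, let $\xi_i:=\mathbf 1_{D_i}\,dA_i/dV$, so that $(f,\xi_i)=\int_{D_i}f\,dA_i$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bessel}
\sum_{i\in I}v_i(f,\xi_i)^2\leq C\|f\|^2\quad\text{for all }f,\qquad\text{and in particular}\quad v_i\|\xi_i\|^2\leq C.
\end{equation}
Let $P_i$ be the positive measure $v_i\,\xi_i(\gamma(0))\,\xi_i(\gamma(t))\,dP(\gamma)$, which is carried by the paths that start and end in $D_i$. Summing \eqref{eq:FK} over the functions $\sqrt{v_i}\,\xi_i$ gives the trace formula
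\begin{equation}\label{eq:trace}
\Theta(\Omega):=\sum_le^{-t\mu_l(\Omega)}\sum_{i\in I}v_i(f_l^\Omega,\xi_i)^2=\sum_{i\in I}P_i\{\gamma\subset\Omega\},
\end{equation}
in which every term on either side is non-negative.

\begin{prop}\label{prop:strategy}
For every open set $\Omega\subset M$, we have
\[
\sum_{\mu_l(\Omega)\leq1}e^{-t\mu_l(\Omega)}\leq C\,\Theta(\Omega).
\]
\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:detect} to each $f_l^\Omega$ with $\mu_l(\Omega)\leq1$, and then extend the sum to all $l$. This bounds the left-hand side by
\[
C\sum_{i\in I}\sum_pv_i\sum_le^{-t\mu_l(\Omega)}(f_l^\Omega,\omega_{i,p}\xi_i)^2.
\]
By \eqref{eq:FK} and the positivity of $P$, the term with indices $i$ and $p$ is at most $\|\omega_{i,p}\|_\infty^2\,P_i\{\gamma\subset\Omega\}$.
\end{proof}

\section{Multiplicities}\label{sec:mult}

We now prove Theorem~\ref{thm:main} by bounding the quantity
\[
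Z:=\sum_{0\leq\mu_l(M)\leq1}e^{-t\mu_l(M)},
\]
which is at least $m_k(M)$. None of the constants in this section depends on $t$.

Let $Y$ be a random subset of $I$ that contains each index independently with probability $1/t$, and let
\[
M_Y:=M\setminus\bigcup_{y\in Y}\overline{D_y(1)}.
\]
We estimate the expectation of $\Theta(M_Y)$ from each side of \eqref{eq:trace}, starting with the geometric one.

\begin{prop}\label{prop:geometric}
We have $\EE\,\Theta(M_Y)\leq Ce^{-s/(2t)}Z+Cn/t+C\sqrt n\,e^{C_1t}$.
\end{prop}
\begin{proof}
By \eqref{eq:bottom} and \eqref{eq:bessel}, each measure $P_i$ has mass at most $Ce^{C_1t}$. The exceptional indices thus contribute at most $C\sqrt n\,e^{C_1t}$ to \eqref{eq:trace}.

Let $i$ be regular. The operator $L_{\Omega_i}$ is positive and $e^{-t\mu}\leq1/(t\mu)$ for $\mu>0$, so
\[
P_i\{\gamma\subset\Omega_i\}\leq\frac{v_i}t\,(\xi_i,L_{\Omega_i}^{-1}\xi_i)=\frac{v_i}t\sup_{0\neq u\in H_0^1(\Omega_i)}\frac{(u,\xi_i)^2}{Q(u)}=\frac1t
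\]
by the definition of $v_i$.

Now consider a path that starts in $D_i$ and leaves $\Omega_i$. The indices $j$ such that $D_j(1)$ meets the path span a connected subgraph of $\calG$. This subgraph contains a vertex within distance $1$ of $[i]$ and a vertex at distance at least $s+1$ from $[i]$, hence a simple path with at least $s+1$ vertices. By Lemma~\ref{lem:graph}, at least $s/2$ of them are ordinary indices. The original path therefore lies in $M_Y$ with probability at most $(1-1/t)^{s/2}\leq e^{-s/(2t)}$. Altogether,
\[
\EE\,\Theta(M_Y)\leq C\sqrt n\,e^{C_1t}+Cn/t+e^{-s/(2t)}\,\Theta(M).
\]

To bound $\Theta(M)$, we split the spectrum of $L_M$ into the negative eigenvalues, those in $[0,1]$, and those larger than $1$. Using \eqref{eq:bottom} and \eqref{eq:bessel}, we get
\[
\Theta(M)\leq Cke^{C_1t}+CZ+e^{-t}\sum_{i\in I}v_i\|\xi_i\|^2\leq Ce^{C_1t}+CZ+Cn/t.\qedhere
\]
\end{proof}

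On the spectral side, the deletion has little effect.

\begin{prop}\label{prop:spectral}
We have $\EE\,\Theta(M_Y)\geq cZ-Cn/t$.
\end{prop}
\begin{proof}
For $y\in Y$, let $\alpha_y$ be a smooth function with compact support in $D_y$ and bounded gradient, equal to $\pi/2$ on $D_y(3/2)$. We have the standard localization identity
\[
Q(f\cos\alpha_y)+Q(f\sin\alpha_y)=Q(f)+\int_{D_y}f^2|\nabla\alpha_y|^2\,dA_y,
\]
and $Q(f\sin\alpha_y)\geq0$ because $D_y$ is stable. We apply this to each $y\in Y$ in turn, and recall that $dV\leq C\,dA_y$ on $D_y$. The function $\widetilde f:=f\prod_{y\in Y}\cos\alpha_y\in H_0^1(M_Y)$ then satisfies
\[
Q(\widetilde f)\leq Q(f)+C\sum_{y\in Y}\int_{D_y}f^2\,dA_y\qquad\text{and}\qquad\|\widetilde f\|^2\geq\|f\|^2-C\sum_{y\in Y}\int_{D_y}f^2\,dA_y.
\]
Let $R:=C\sum_{y\in Y}E_y$, with $C$ large enough. By \eqref{eq:poincare}, the inequalities
\begin{equation}\label{eq:cutoff}
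Q(\widetilde f)\leq Q(f)+R(f)\qquad\text{and}\qquad\|\widetilde f\|^2\geq\|f\|^2-R(f)
\end{equation}
hold on a subspace of $H^1(M)$ of codimension at most $|Y|$.

Let $F$ be the span of the eigenfunctions $f_l^M$ with $0\leq\mu_l(M)\leq1$. By Lemma~\ref{lem:detect}, we have $\dim F\leq Cn$. Let $0\leq\kappa_1\leq\kappa_2\leq\cdots$ be the eigenvalues of the form $Q+R$ on $F$.

Suppose that $\kappa:=\kappa_{l+|Y|}$ is at most $t^{-1/2}\leq1/2$. The span of the first $l+|Y|$ eigenvectors contains a subspace of dimension $l$ on which \eqref{eq:cutoff} holds. On that subspace, $R(f)\leq Q(f)+R(f)\leq\kappa\|f\|^2$ since $Q\geq0$ on $F$. The map $f\mapsto\widetilde f$ is thus injective there, and the min-max principle gives
\[
\mu_l(M_Y)\leq\frac{\kappa}{1-\kappa}\leq\min\left\{1,\ \kappa+\frac2t\right\}.
\]
Together with Proposition~\ref{prop:strategy}, this implies
\begin{equation}\label{eq:shift}
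C\,\Theta(M_Y)\geq e^{-2}\left(\sum_le^{-t\kappa_l}-|Y|-e^{-\sqrt t}\dim F\right).
\end{equation}

By Proposition~\ref{prop:lower}, each $f_l^M\in F$ satisfies $\EE\,R(f_l^M)\leq CE(f_l^M)/t\leq C/t$. We compute the trace in this basis and apply Jensen's inequality, first to the spectral measure of each basis vector and then to the expectation. This gives
\[
\EE\sum_le^{-t\kappa_l}\geq\sum_{0\leq\mu_l(M)\leq1}\exp\left(-t\mu_l(M)-t\,\EE\,R(f_l^M)\right)\geq e^{-C}Z.
\]
Since $\EE|Y|\leq Cn/t$ and $e^{-\sqrt t}\leq2/t$, the result follows by taking expectations in \eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:geometric} and~\ref{prop:spectral} give a constant $C_2$, depending only on $k$, such that
\[
Z\leq C_2\left(e^{-s/(2t)}Z+\frac nt+\sqrt n\,e^{C_1t}\right)
\]
for every $t\geq4$. Recall that $s=\lfloor c_0\log n\rfloor$. We take $t:=\eps s$, where $\eps>0$ is small enough that $C_2e^{-1/(2\eps)}\leq1/2$ and $C_1c_0\eps\leq1/4$. For $n$ large we have $t\geq4$, and hence
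\[
m_k(M)\leq Z\leq2C_2\left(\frac n{\eps s}+n^{3/4}\right)\leq\frac{Cn}{\log n}.\qedhere
\]
\end{proof}

\begin{rem}
Colin de Verdi\`ere's conjecture was also formulated for Schr\"odinger operators with arbitrary potentials. Our proof does not cover these, because Section~\ref{sec:super} uses that supersolutions are superharmonic.
\end{rem}

\section{Graphs}\label{sec:graphs}

In this section, we prove Theorem~\ref{thm:graphs}. For a set $U$ of vertices, $H_U$ denotes the corresponding principal submatrix of $H$. If $H$ is a Schr\"odinger operator and $H_U$ is positive definite, then the Neumann series shows that the entries of $H_U^{-1}$ are non-negative and increase with $U$. We write $B_r(x)$ for the closed ball of radius $r$ around a vertex $x$. The analogue of Proposition~\ref{prop:lower} is the following.

\begin{lem}\label{lem:graphlower}
Let $H$ be a Schr\"odinger operator on a finite graph of maximal degree at most $d$, and let $s\geq1$. Suppose that $H$ is positive definite on every ball of radius $s+1$. Let $V$ be the diagonal matrix with entries
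\[
v_x:=\min\{\langle u,Hu\rangle\,:\,u(x)=1,\ u=0\text{ outside }B_s(x)\}=1/H_{B_s(x)}^{-1}(x,x).
\]
Then $H+dV$ is positive semidefinite.
\end{lem}
\begin{proof}
Write $w_{xy}:=-H(x,y)$ for an edge $xy$. Let $g_x$ be the function supported in $B_{s+1}(x)$ such that $g_x(x)=1$ and $Hg_x=0$ on the rest of that ball. We have
\[
H(x,x)-\sum_{y\sim x}w_{xy}g_x(y)=\langle g_x,Hg_x\rangle>0.
\]
It follows that $\langle f,(H+dV)f\rangle$ is at least the sum over all edges $xy$ of
\begin{equation}\label{eq:edge}
(w_{xy}g_x(y)+v_x)f(x)^2+(w_{xy}g_y(x)+v_y)f(y)^2-2w_{xy}f(x)f(y).
\end{equation}

Fix an edge $xy$, and let $U:=B_{s+1}(x)\cap B_{s+1}(y)$, which contains $B_s(x)$ and $B_s(y)$. The Schur complement of $H_U$ onto $\{x,y\}$ is a positive definite matrix $\left(\begin{smallmatrix}a&-b\\-b&a'\end{smallmatrix}\right)$ with $b\geq w_{xy}$. Monotonicity in the domain gives
\[
g_x(y)\geq\frac b{a'},\qquad g_y(x)\geq\frac ba,\qquad v_x\geq a-\frac{b^2}{a'},\qquad v_y\geq a'-\frac{b^2}a.
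\]
Let $\rho:=b/\sqrt{aa'}$ and $\beta:=w_{xy}/\sqrt{aa'}$, so that $0<\beta\leq\rho<1$. With $X:=\sqrt a\,f(x)$ and $X':=\sqrt{a'}f(y)$, the expression \eqref{eq:edge} is at least
\[
(\beta\rho+1-\rho^2)(X^2+X'^2)-2\beta XX'.
\]
This is non-negative because $\beta\rho+1-\rho^2-\beta=(1-\rho)(1+\rho-\beta)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
After subtracting a multiple of the identity, we may assume that the second eigenvalue of $H$ is $0$. Then $H$ has one negative eigenvalue, and we must bound its nullity $m$. Let $s:=\lfloor\log n/(8\log d)\rfloor$. If $s<3$, then $\log n<24d$ and there is nothing to prove, so we assume that $s\geq3$.

Call $x$ exceptional if $H$ is not positive definite on $B_{s+1}(x)$. Suppose that two exceptional vertices are at distance at least $2s+6$. The balls of radius $s+2$ around them are strictly larger than those of radius $s+1$, so $H$ has a negative eigenvalue on each by the Perron--Frobenius theorem. These balls are disjoint and no edge joins them, so $H$ has two negative eigenvalues, which is false. Hence there are at most $d^{2s+6}\leq\sqrt n$ exceptional vertices.

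We delete them and apply Lemma~\ref{lem:graphlower} to the restriction $H'$ of $H$ to the remaining graph. The matrix $L:=V^{-1/2}H'V^{-1/2}$ has nullity at least $m-\sqrt n$. It has at most one negative eigenvalue, which is at least $-d$.

Let $t>0$ and $Z:=\tr e^{-tL}$. For $\kappa$ large, the matrix $\kappa-L$ has non-negative entries, so expanding $e^{-tL}=e^{-t\kappa}e^{t(\kappa-L)}$ writes $Z$ as a sum of non-negative weights over closed walks. The walks from $x$ that stay in $B:=B_s(x)$ have total weight
\[
e^{-tL_B}(x,x)\leq L_B^{-1}(x,x)/t=1/t,
\]
and every other walk from $x$ visits more than $s$ vertices. Let $L'$ be obtained from $L$ by deleting a random set $Y$ that contains each vertex independently with probability $1/s$. Then
\[
\EE\tr e^{-tL'}\leq n/t+Z/e.
\]
On the other hand, Cauchy interlacing gives $\tr e^{-tL'}\geq Z-e^{dt}-|Y|$. Therefore
\[
(1-1/e)(m-\sqrt n)\leq(1-1/e)Z\leq\frac nt+\frac ns+e^{dt},
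\]
and the theorem follows by taking $t:=\log n/(2d)$.
\end{proof}

\end{document}
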